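\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Nn}{\mathfrak{N}}

\title{Positive scalar curvature above the action dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gromov-Lawson-Rosenberg conjecture is usually verified one group at a time, by computing the homology of the group and then finding enough manifolds of positive scalar curvature. We give a construction at the prime $2$ which needs no such computation.

Let $\Gamma$ be any discrete group, finite or infinite, acting properly and effectively on a contractible $d$-manifold. We prove that every unoriented bordism class of $B\Gamma$ of dimension $n>d$ contains a manifold of positive scalar curvature. This bound is sharp. We also realize every integral homology class of order two when $n\geq d+3$, and every Eilenberg-Mac Lane summand of $ko_n(B\Gamma)$ when $n\geq d+10$. For finite groups we obtain bounds depending only on the rank. The method is to apply the localization formula to the square of a manifold.
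\end{abstract}

\section{Introduction}

Two constructions account for most known manifolds of positive scalar curvature. The first is surgery in codimension at least three \cite{GL,SY}, which turns the existence problem into a question about bordism. The second is shrinking the fibres of a bundle, and it is the one we use directly.

\begin{lem}[{\cite[1.6, 1.7]{RS95}}]\label{bundle}
Let $F$ be a closed manifold of positive scalar curvature. The total space of a bundle over a closed manifold with fibre $F$, whose structure group acts by isometries, admits positive scalar curvature.
\end{lem}

In particular this applies to the projective bundle of a real vector bundle of rank at least three. We call a bordism or homology class \emph{positive} if it is represented by a closed manifold of positive scalar curvature. The manifold may be empty, and is required to be oriented or spin when the theory is. The positive classes form a subgroup, which is preserved by induced maps.

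\subsection{The conjecture}

The Gromov-Lawson-Rosenberg conjecture predicts that a closed spin manifold of dimension $n\geq5$ has positive scalar curvature exactly when its index in $KO_n(C^*_{red}\pi_1)$ vanishes. If the universal cover is not spin there is no index, and the corresponding question is whether such a metric always exists.

Stolz \cite{St92} proved the conjecture in the simply connected case, and Schick \cite{Sch} disproved it for $\Z^4\times\Z/3$. For finite groups it holds after multiplication by enough Bott manifolds \cite{RS95}. Without this stabilization, it was proved for groups with periodic cohomology in \cite{BGS}. Malhotra \cite{Mal}, partly in joint work with Joachim and with Rodtes, proved it for the dihedral groups, $(\Z/2)^2$, $(\Z/2)^3$ and the semi-dihedral group of order $16$. The case of $\Z/4\times\Z/4$ is treated in \cite{BGR}. Results for abelian groups of higher rank are in \cite{BR,Ha,Jo}.

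These results rest on detailed knowledge of the homology of the group. Much of \cite{Mal}, for example, is spent matching projective bundles against the classes of $ko_*(BG)$ which are detected in mod $2$ homology. We show that projective bundles are plentiful for every group, once the dimension exceeds a simple geometric invariant.

\begin{df}
A smooth action of a discrete group $\Gamma$ on a manifold $V$ without boundary is \emph{admissible} if it is proper, $V$ has the mod $2$ homology of a point, and no element of order two acts trivially.
\end{df}

The least dimension of such a $V$ is a variant of the action dimension of \cite{BKK}. Examples are finite subgroups of $O(d)$ acting on $\R^d$, discrete groups of isometries of symmetric spaces of non-compact type, crystallographic groups, and mapping class groups in genus at least three acting on Teichm\"uller space. The action need not be cocompact.

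In the next three theorems $\Gamma$ acts admissibly on a manifold of dimension $d$, and $u:M\to B\Gamma$ denotes the classifying map. We write $\Nn_*$ for unoriented bordism.

\begin{thm}\label{A}
If $n>d$, every class in $\Nn_n(B\Gamma)$ is positive. Consequently, let $M$ be a closed connected manifold of dimension $n>\max(d,4)$, with fundamental group $\Gamma\times\Z/2$, orientation character the second projection, and non-spin universal cover. Then $M$ admits positive scalar curvature.
\end{thm}

So the existence problem for these manifolds is solved in all dimensions $n\geq5$ when $\Gamma$ is a finite subgroup of $O(4)$, a discrete group of isometries of hyperbolic $3$- or $4$-space, or a crystallographic group of dimension at most $4$. The torus shows that $n>d$ cannot be weakened to $n\geq d$; see Example \ref{sharp}.

\begin{thm}\label{B}
If $n\geq d+3$, every element of order two in $H_n(B\Gamma;\Z)$ is positive. Consequently, a closed connected oriented manifold $M$ of dimension $n\geq\max(d+3,5)$, with fundamental group $\Gamma$ and non-spin universal cover, admits positive scalar curvature if $2u_*[M]=0$.
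\end{thm}

For spin manifolds we use a natural homomorphism
$$\theta:H_{n+6}(X;\F)\to ko_n(X),$$
recalled in Section 5. Its image is the part of $ko_n(X)$ coming from Eilenberg-Mac Lane summands of the $ko$-module $ko\wedge X_+$.

\begin{thm}\label{C}
If $n\geq d+10$, every element in the image of $\theta:H_{n+6}(B\Gamma;\F)\to ko_n(B\Gamma)$ is represented by a spin $\RP^7$-bundle with structure group $SO(8)$. Consequently, a closed connected spin $n$-manifold with fundamental group $\Gamma$ admits positive scalar curvature if its $ko$-fundamental class lies in this image.
\end{thm}

For finite groups there is also a bound which is uniform in infinite families, such as the groups $SL_k(\Z/2^s)$ with $k$ fixed.

\begin{thm}\label{D}
For every $r$ there is a number $N_r$ with the following property. If $\Gamma$ is a finite group all of whose $2$-subgroups are generated by at most $r$ elements, then the conclusions of Theorems \ref{A}, \ref{B} and \ref{C} hold for all $n\geq N_r$.
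\end{thm}

These theorems fall short of the full conjecture. They do not treat odd torsion, integral classes of order greater than two, or the part of $ko_*(B\Gamma)$ outside the image of $\theta$. Theorem \ref{A} is a complete existence result for its class of manifolds, while Theorems \ref{B} and \ref{C} remove one part of the obstruction group for all groups at once.

\subsection{The structure and content of the paper}

Section 2 contains the main argument. It shows that every mod $2$ homology class of degree greater than $d$ is a sum of products, each having a real projective space as a factor. It then shows that this factor can be made large. Sections 3, 4 and 5 turn these products into unoriented, oriented and spin manifolds of positive scalar curvature. Section 6 proves Theorem \ref{D}.

\subsection{Our method}

We use the following known reductions.

\begin{thm}\label{reduce}
Let $M$ be a closed connected manifold of dimension $n\geq5$. In each of the following situations $M$ admits positive scalar curvature.
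\begin{enumerate}
\item[(i)] The stable normal bundle of $M$ lifts to a $2$-connected map $M\to B$, for a fibration $B\to BO$, and $M$ is $B$-bordant to a manifold of positive scalar curvature.
\item[(ii)] $M$ is oriented, its universal cover is not spin, and $u_*[M]\in H_n(B\pi_1M;\Z)$ is positive.
\item[(iii)] $M$ is spin and its fundamental class in $ko_n(B\pi_1M)$ is positive.
\end{enumerate}
\end{thm}

Part (i) is the bordism theorem of Gromov and Lawson \cite{GL}, in the general form found in \cite{EF}. Parts (ii) and (iii) are due to Jung and Stolz; see \cite[Theorem 4.11]{RS01} and \cite{Fu}.

Several ideas below have earlier sources. Extracting information about $M$ from the fixed points of a permutation of the factors of a power of $M$ goes back to Conner and Floyd \cite{CF} and Quillen \cite{Q}. Detection of cohomology on elementary abelian subgroups and their centralizers is due to Henn, Lannes and Schwartz \cite{HLS}. For finite groups and complex representations, bounds like Proposition \ref{iterate} were obtained by Kuhn \cite{Ku} and Totaro \cite{To} from Symonds' regularity theorem. The proof given here is different and applies to infinite groups. Lemma \ref{large} extends the idea, used by Joachim \cite{Jo} for toral classes, of replacing tori by projective spaces. The use of a bundle transfer in Section 5 follows Stolz \cite{St92}.

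\section{Homology above the action dimension}

\subsection{Preliminaries}

Homology and cohomology have coefficients in $\F$ unless stated otherwise, and we write $H_*(\Gamma)$ for $H_*(B\Gamma)$. Let $e_j\in H_j(\RP^\infty)$ be the class of $\RP^j$, and write $H^*(\RP^\infty)=\F[t]$.

If $H$ and $K$ are commuting subgroups of $\Gamma$, multiplication $H\times K\to\Gamma$ defines a product
$$H_*(H)\otimes H_*(K)\to H_*(\Gamma),\qquad y\otimes z\mapsto y\cdot z.$$
By an involution we mean an element of order two. For an involution $g$ we write $C(g)$ for its centralizer and $e_j(g)$ for the generator of $H_j(\langle g\rangle)$. By Thom's theorem any $z\in H_*(C(g))$ is represented by a closed manifold $Z$. Then $e_j(g)\cdot z$ is represented by $\RP^j\times Z$.

Fix an admissible action of $\Gamma$ on a $d$-manifold $V$. By Smith theory the fixed set $V^g$ of an involution has the mod $2$ homology of a point. It is therefore a non-empty connected submanifold. Its codimension $c(g)$ is at least one.

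\begin{ex}
Let $\Gamma$ be the quaternion group of order $8$, acting on $V=\R^4$. The only involution is the central element $g$, and $c(g)=4$. The periodicity class restricts to $t^4$ on $\langle g\rangle$, and it follows that $H_{4k+i}(\Gamma)=e_{4k}(g)\cdot H_i(\Gamma)$ for $0\leq i\leq3$. So every class of degree $m>4$ is a product $e_j(g)\cdot z$ with $j\geq c(g)$.
\end{ex}

We now show that this pattern is general.

\subsection{The localization formula}

Let $N$ be a manifold with a smooth $\Z/2$-action, and let $\alpha$ be a compactly supported class in the Borel cohomology $H^*_{\Z/2}(N)$. Integration gives an element $\int_N\alpha\in\F[t]$ of degree $|\alpha|-\dim N$. The localization formula states that
\begin{equation}\label{loc}
\int_N\alpha=\sum_F\int_F\frac{\alpha|_F}{e(\nu_F)}\quad\text{in }\F[t,t^{-1}].
\end{equation}
Here $F$ runs over the components of the fixed set, and
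$$e(\nu_F)=\sum_i t^{\operatorname{rk}\nu_F-i}w_i(\nu_F)$$
is the equivariant Euler class of the normal bundle. For closed $N$ see \cite{AP}. The compactly supported case follows by doubling an invariant compact neighbourhood of the support.

\begin{thm}\label{detect}
If $m>d$, then $H_m(\Gamma)$ is spanned by the products $e_j(g)\cdot z$, where $g$ is an involution, $j\geq c(g)$ and $z\in H_{m-j}(C(g))$.
\end{thm}

\begin{proof}
Let $v\in H^m(\Gamma)$ vanish on all these products. We must show that $\langle v,x\rangle=0$ for every $x\in H_m(\Gamma)$.

Since $V$ is mod $2$ acyclic, $E\Gamma\times_\Gamma V\to B\Gamma$ is an isomorphism in homology. So $x$ is represented by a closed manifold $M^m\to E\Gamma\times_\Gamma V$. This gives a principal $\Gamma$-bundle $\widetilde M\to M$ and an equivariant map $f:\widetilde M\to V$. The map $f$ is proper, because $M$ is compact and the action on $V$ is proper.

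Consider the $2m$-manifold
$$N=(\widetilde M\times\widetilde M)/\Gamma,$$
where $\Gamma$ acts diagonally. Let $\tau$ interchange the two factors. It commutes with $\Gamma$, so the Borel construction $N_{h\Z/2}$ carries a principal $\Gamma$-bundle. We use this to pull $v$ back to $H^m_{\Z/2}(N)$.

The diagonal $\Delta\subset V\times V$ has a Thom class
$$U\in H^d_{\Gamma\times\Z/2}(V\times V,\,V\times V\setminus\Delta).$$
Pulling back by $f\times f$ gives a class $\xi\in H^d_{\Z/2}(N,N\setminus K)$, where
$$K=\{(a,b):f(a)=f(b)\}/\Gamma.$$
The set $K$ is compact, since $f$ is proper and $M$ is compact. Now $\int_N\xi v$ has degree $d+m-2m<0$, and so
\begin{equation}\label{zero}
\int_N\xi v=0.
\end{equation}

Next we evaluate the right hand side of (\ref{loc}) for $\alpha=\xi v$. A point $[a,b]$ is fixed by $\tau$ exactly when $(b,a)=(ga,gb)$ for some $g\in\Gamma$. As $\Gamma$ acts freely on $\widetilde M$, this means that $b=ga$ and $g^2=1$. The fixed set is therefore the disjoint union of the $m$-manifolds
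$$F_g=\{(a,ga):a\in\widetilde M\}/C(g)\cong\widetilde M/C(g),$$
where $g$ runs over the conjugacy classes of elements with $g^2=1$. Each has normal bundle of rank $m$. Only finitely many components meet $K$.

For $g=1$ we have $F_1=M$. The class $v$ restricts to its ordinary pullback to $M$, which has top degree. The class $\xi$ restricts to the equivariant Euler class of the normal bundle of $\Delta$. On this bundle $\tau$ acts by $-1$, so $\xi|_M=t^d+\cdots$. Here and in $e(\nu)=t^m+\cdots$, the omitted terms have coefficients of positive degree in $H^*(M)$, and these are killed by $v$. The contribution of $F_1$ is thus
\begin{equation}\label{main}
\langle v,x\rangle\,t^{d-m}.
\end{equation}

Now let $g$ be an involution. The element $(g,\tau)\in\Gamma\times\Z/2$ fixes $\{(a,ga)\}$ pointwise. The stabilizer of this set is $C(g)\times\langle(g,\tau)\rangle$, and it projects to $\Gamma$ by the multiplication map $C(g)\times\langle g\rangle\to\Gamma$. Hence
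$$v|_{F_g}=\sum_j t^jv_j,\qquad v_j\in H^{m-j}(C(g)),\qquad \langle v_j,z\rangle=\langle v,e_j(g)\cdot z\rangle.$$
By hypothesis $v_j=0$ for $j\geq c(g)$. So every non-zero coefficient of $v|_{F_g}$ has degree greater than $m-c(g)$.

On $\{(a,ga)\}$ the map $f\times f$ factors through the graph $\{(p,gp):p\in V\}\cong V$. The element $(g,\tau)$ acts trivially on the graph, and the graph meets $\Delta$ in $V^g$. So $\xi|_{F_g}$ is pulled back from
$$H^*_{C(g)}(V,V\setminus V^g)\otimes\F[t].$$
By the Thom isomorphism the first factor vanishes in degrees below $c(g)$. Thus every non-zero coefficient of $\xi|_{F_g}$ has degree at least $c(g)$.

It follows that the coefficients of $(\xi v)|_{F_g}$ have degree greater than $m=\dim F_g$, and $F_g$ contributes nothing. Comparing (\ref{loc}), (\ref{zero}) and (\ref{main}) gives $\langle v,x\rangle=0$.
\end{proof}

\subsection{Elementary abelian subgroups}

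For oriented and spin manifolds we will need the projective factor to be larger than Theorem \ref{detect} guarantees. We first apply that theorem repeatedly.

\begin{prop}\label{iterate}
The group $H_*(\Gamma)$ is spanned by the products $y\cdot z$, where $E\subset\Gamma$ is an elementary abelian $2$-subgroup (possibly trivial), $y\in H_*(E)$, and $z\in H_*(C(E))$ has degree at most $d$.
\end{prop}

\begin{proof}
Every class is such a product with $E$ trivial, if we ignore the condition on the degree of $z$. So consider a product $y\cdot z$ with $|z|>d$. The centralizer $C(E)$ also acts admissibly on $V$. By Theorem \ref{detect}, $z$ is a sum of classes $e_j(g)\cdot z'$, with $g\in C(E)$ an involution, $j\geq1$, and $z'\in H_*(C(E'))$ for $E'=\langle E,g\rangle$. We have
$$y\cdot(e_j(g)\cdot z')=(y\cdot e_j(g))\cdot z',$$
where $y\cdot e_j(g)\in H_*(E')$ and $|z'|<|z|$. The result follows by induction on $|z|$.
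\end{proof}

The next lemma does not depend on the rank of $E$. This is why the bounds in our theorems exceed $d$ only by a constant.

\begin{lem}\label{large}
Let $E$ be an elementary abelian $2$-group and $D\geq1$. Then $H_D(E)$ is spanned by the products $e_j(g)\cdot y$ with $1\neq g\in E$, $y\in H_{D-j}(E)$ and $j>D/2$.
\end{lem}

\begin{proof}
We may assume that $E=\F^{\,r}$ with $r\geq1$, so that $H^*(E)=\F[x_1,\dots,x_r]$. Let $P$ be a non-zero homogeneous polynomial of degree $D$. Its pullback under multiplication $\langle g\rangle\times E\to E$ is $P(x+tg)$. So we must find $g\neq0$ for which $P(x+tg)$ has degree greater than $D/2$ in $t$.

Let $\mu(g)$ be the multiplicity of $P$ at $g$, that is, the lowest degree of a monomial in $P(x+g)$. By homogeneity, $P(x+tg)$ has degree $D-\mu(g)$ in $t$.

The Schwartz-Zippel inequality with multiplicities \cite{DKSS} says that, for a non-zero polynomial of degree $D$ in $r$ variables and a finite set $S$ of scalars, the multiplicities at the points of $S^r$ add up to at most $D|S|^{r-1}$. Since $\mu(0)=D$, we get
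$$\sum_{g\neq0}\mu(g)\leq D(2^{r-1}-1)<\frac D2\,(2^r-1).$$
Hence $\mu(g)<D/2$ for some $g\neq0$.
\end{proof}

\begin{thm}\label{room}
If $m>d$, then $H_m(\Gamma)$ is spanned by the products $e_j(g)\cdot z$, where $g$ is an involution, $z\in H_{m-j}(C(g))$ and $j>(m-d)/2$.
\end{thm}

\begin{proof}
By Proposition \ref{iterate} it suffices to consider $y\cdot z$, with $y\in H_D(E)$, $z\in H_*(C(E))$ and $D\geq m-d$. By Lemma \ref{large}, $y$ is a sum of classes $e_j(g)\cdot y'$ with $j>D/2$. Both $E$ and $C(E)$ lie in $C(g)$. So $(e_j(g)\cdot y')\cdot z=e_j(g)\cdot(y'\cdot z)$ has the required form.
\end{proof}

\section{Unoriented manifolds}

A product $e_j(g)\cdot z$ is positive as soon as $j\geq2$. To obtain the sharp bound we must also deal with $j=1$, which occurs in Theorem \ref{detect} only when $g$ acts as a reflection.

\begin{prop}\label{mod2}
If $n>d$, every class in $H_n(\Gamma)$ is positive.
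\end{prop}

\begin{proof}
We argue by induction on $d$, for all groups at once. If $d=0$ then $\Gamma$ has no involutions, and $H_n(\Gamma)=0$ by Theorem \ref{detect}.

In general, Theorem \ref{detect} and Lemma \ref{bundle} leave only the products $e_1(g)\cdot z$ with $c(g)=1$. Since $H^1(V)=0$, the connected hypersurface $V^g$ separates $V$ into two components, which $g$ interchanges. So
$$C(g)=\langle g\rangle\times\Gamma',$$
where $\Gamma'$ is the subgroup preserving each component.

The action of $\Gamma'$ on $V^g$ is admissible. Indeed, suppose an involution in $\Gamma'$ fixed $V^g$ pointwise. It would also fix the normal direction, since it preserves the two sides, and so it would act trivially on $V$.

By the K\"unneth theorem we can write $z=\sum_i e_i(g)\cdot z_i$ with $z_i\in H_{n-1-i}(\Gamma')$. The product $e_1(g)\cdot e_i(g)$ is a multiple of $e_{i+1}(g)$. So the terms of $e_1(g)\cdot z$ with $i\geq1$ are positive. The remaining term is $e_1(g)\cdot z_0$. Here $z_0$ has degree $n-1>\dim V^g$, so it is positive by induction, and hence so is its product with a circle.
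\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For any space $X$, the module $\Nn_*(X)$ is free over $\Nn_*$ on any set of manifolds whose fundamental classes form a basis of $H_*(X)$ \cite{CF}. By Proposition \ref{mod2} we can choose the basis elements of degree $n$ to have positive scalar curvature.

It remains to consider multiples of elements of $\Nn_*$ of positive degree. The ring $\Nn_*$ is generated by the spaces $\RP^{2k}$ with $k\geq1$, together with real Milnor hypersurfaces which are projective bundles with fibres of dimension at least three. All these have positive scalar curvature. So every class in $\Nn_n(B\Gamma)$ is positive.

For a manifold $M$ as in the theorem, the map $M\to B\Gamma\times BO$ is an isomorphism on $\pi_1$. It is onto on $\pi_2$ because the universal cover is not spin. The bordism theory of $B\Gamma\times BO\to BO$ is $\Nn_*(B\Gamma)$, so Theorem \ref{reduce}(i) applies.
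\end{proof}

\begin{ex}\label{sharp}
Let $\Gamma=\Z^d$ act on $\R^d$, and consider the mod $2$ fundamental class of the torus $T^d$. For $d=2$ it is not positive, because every map from $S^2$ or $\RP^2$ to $T^2$ is null-homotopic. For $3\leq d\leq7$ the same follows from the descent argument of Schoen and Yau \cite{SY}, applied to the co-oriented hypersurfaces dual to the coordinate classes. So the bound in Theorem \ref{A} cannot be lowered.
\end{ex}

\section{Oriented manifolds}

Let $\zeta$ be a real vector bundle of rank $k$ over a closed manifold $Z$, and let $f:Z\to Y$ be a map. The tautological line bundle $L$, together with $f$, defines a map $\RP(\zeta)\to\RP^\infty\times Y$. Write $a=w_1(L)$, and let $\bar w(\zeta)=w(\zeta)^{-1}$. Integration over the fibre sends $a^{k-1+i}$ to $\bar w_i(\zeta)$. So the image of the fundamental class is
\begin{equation}\label{proj}
[\RP(\zeta)]\longmapsto\sum_{i\geq0}e_{k-1+i}\times f_*(\bar w_i(\zeta)\cap[Z]).
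\end{equation}
The vertical tangent bundle $T_v$ satisfies $T_v\oplus\R\cong\zeta\otimes L$.

Let $\beta:H_{n+1}(X)\to H_n(X;\Z)$ be the integral Bockstein. Its image consists of the elements killed by two. If $W$ is a closed manifold, the zero set $W'$ of a transverse section of $\det TW$ is oriented, and it represents $\beta[W]$. To see this, cut $W$ along $W'$. The result is an oriented chain which reduces to $[W]$ modulo two and has boundary $\pm2W'$.

\begin{lem}\label{bock}
For any space $Y$, any $z\in H_*(Y)$ and any $j\geq3$, the class $\beta(e_j\times z)\in H_*(\RP^\infty\times Y;\Z)$ is positive.
\end{lem}

\begin{proof}
We fix the total degree and use descending induction on $j$. Represent $z$ by a closed manifold $Z$, and let $\lambda=\det TZ$.

If $j$ is odd then $\RP^j$ is orientable. So $\beta(e_j\times z)$ is represented by $\RP^j\times Z'$, where $Z'$ is the zero set of a transverse section of $\lambda$.

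If $j$ is even, take $W=\RP(\lambda\oplus\R^j)$. Then
$$w_1(W)=(j+1)a+w_1(\lambda)+w_1(Z)=a,$$
so $\det TW\cong L$. A coordinate function on $\R^j$ gives a transverse section of $L^*\cong L$, whose zero set is $\RP(\lambda\oplus\R^{j-1})$. This is a projective bundle with fibres of dimension $j-1\geq3$, so $\beta[W]$ is positive.

By (\ref{proj}), the class of $W$ is $e_j\times z$ plus terms $e_{j'}\times z'$ with $j'>j$. The Bocksteins of those terms are positive by induction, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
An element of order two in $H_n(B\Gamma;\Z)$ is $\beta(x)$ for some $x\in H_{n+1}(\Gamma)$. Since $n+1-d\geq4$, Theorem \ref{room} writes $x$ as a sum of products $e_j(g)\cdot z$ with $j\geq3$. Each is the image of $e_j\times z$ under a map $\RP^\infty\times BC(g)\to B\Gamma$. So $\beta(x)$ is positive by Lemma \ref{bock}. The statement about manifolds follows from Theorem \ref{reduce}(ii).
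\end{proof}

\section{Spin manifolds}

\subsection{The Eilenberg-Mac Lane summands}

Let $A(1)$ be a finite spectrum whose cohomology is free of rank one over the algebra generated by $Sq^1$ and $Sq^2$. Its cells lie in dimensions $0$ to $6$, and $2$-locally $ko\wedge A(1)\simeq H\F$ as $ko$-modules. Projection onto the top cell gives a map of $ko$-modules
$$\theta:H\F\to\Sigma^6ko.$$
This induces the homomorphism $\theta$ of the introduction. Its image consists of classes killed by two and by the Bott element.

A free summand of $H^*(X)$ over this algebra, generated in degree $n$, splits a copy of $\Sigma^nH\F$ off $ko\wedge X_+$. The generator of its homotopy lies in the image of $\theta$. For elementary abelian groups these summands are described in \cite{BG}. Below we use only that $\theta$ is a map of $ko$-modules.

\subsection{Projective bundles}

Let $\zeta$ be the universal oriented bundle of rank $8$ over $BSO(8)$, and let $P=\RP(\zeta)$. Since $w_1(\zeta)=0$, we have
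$$w_1(\zeta\otimes L)=8a=0,\qquad w_2(\zeta\otimes L)=\binom82a^2+w_2(\zeta)=w_2(\zeta).$$
So the virtual bundle $\zeta-\zeta\otimes L$ over $P$ is spin, and we fix a spin structure on it.

Let $W=\Sigma^{-1}BSO(8)^\zeta$ be the desuspended Thom spectrum. The Pontrjagin-Thom construction for the bundle $P\to BSO(8)$ gives a map $W\to P^{\zeta-\zeta\otimes L}$. We follow it by the Thom isomorphism and by the map $P\to\RP^\infty$ classifying $L$. For any space $Y$ this gives a transfer
$$T:h_*(W\wedge Y_+)\to h_*(\RP^\infty\times Y),$$
where $h$ is $MSpin$ or any $ko$-module spectrum. The Thom isomorphism is defined by a Thom class and the module action. Hence $T$ commutes with the orientation $MSpin\to ko$ and with maps of $ko$-modules. In particular it commutes with $\theta$.

For $h=MSpin$ the transfer has the following description. An element of the source is a closed manifold $Z\to Y$, with an oriented bundle $\zeta$ of rank $8$ and a spin structure on $TZ\oplus\zeta$. It is sent to the total space $\RP(\zeta)$, which is spin because
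$$T\RP(\zeta)\oplus\R\cong TZ\oplus(\zeta\otimes L).$$
For $h=H\F$ the transfer is given by formula (\ref{proj}).

\begin{lem}\label{hit}
For every $j\geq9$ the class $e_j$ lies in the image of $T:H_j(W)\to H_j(\RP^\infty)$.
\end{lem}

\begin{proof}
Put $i=j-7\geq2$. By (\ref{proj}) we need to know that $\bar w_i\neq0$ in $H^*(BSO(8))=\F[w_2,\dots,w_8]$. Expand
$$\bar w=(1+w_2+\dots+w_8)^{-1}.$$
The coefficient of $w_2^s$ is one. The coefficients of $w_3w_2^s$ and $w_5w_2^s$ are $s+1$, which is odd when $s$ is even. These monomials cover all even $i$, all $i\equiv3\bmod4$, and all $i\equiv1\bmod4$ with $i\geq5$.
\end{proof}

\begin{lem}\label{spin}
For any space $Y$, any $z\in H_*(Y)$ and any $j\geq9$, the class $\theta(e_j\times z)\in ko_*(\RP^\infty\times Y)$ is represented by a spin $\RP^7$-bundle with structure group $SO(8)$.
\end{lem}

\begin{proof}
By Lemma \ref{hit} choose $w\in H_j(W)$ with $T(w)=e_j$. Then
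$$\theta(e_j\times z)=\theta T(w\times z)=T\theta(w\times z).$$
The orientation $MSpin\to ko$ has a $2$-local section as a map of spectra \cite{ABP}. So an odd multiple of $\theta(w\times z)$ lifts to $MSpin_*(W\wedge Y_+)$. Since $\theta(w\times z)$ is killed by two, the class itself lifts. Applying $T$ to a lift gives the required bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We have $n+6-d\geq16$. So by Theorem \ref{room}, $H_{n+6}(\Gamma)$ is spanned by products $e_j(g)\cdot z$ with $j\geq9$. Apply Lemma \ref{spin} with $Y=BC(g)$, and push forward along $\RP^\infty\times BC(g)\to B\Gamma$. The resulting bundles have positive scalar curvature by Lemma \ref{bundle}. The statement about manifolds follows from Theorem \ref{reduce}(iii).
\end{proof}

\begin{cor}
If $n\geq d+10$, whether a closed connected spin $n$-manifold with fundamental group $\Gamma$ admits positive scalar curvature depends only on its class in $ko_n(B\Gamma)/\operatorname{im}\theta$.
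\end{cor}

\begin{proof}
If such a manifold admits positive scalar curvature then its class is positive, and the converse is Theorem \ref{reduce}(iii). By Theorem \ref{C} the subgroup of positive classes contains $\operatorname{im}\theta$.
\end{proof}

\section{Groups of bounded rank}

The proofs of Theorems \ref{B} and \ref{C} used the manifold $V$ only through Proposition \ref{iterate}. For a finite $2$-group $S$, let $d_0(S)$ be the least value of $d$ for which the conclusion of that proposition holds. Dually, it is the least $d$ for which the map
$$H^*(S)\to\prod_EH^*(E)\otimes H^{\leq d}(C_S(E))$$
is injective. We need two known results.

\begin{thm}[{Henn, Lannes and Schwartz \cite{HLS}; see also \cite{Ku}}]\label{hls}
The number $d_0(S)$ is finite, and it depends only on $H^*(S)$ as an unstable module over the Steenrod algebra.
\end{thm}

\begin{thm}[Symonds \cite{Sy}]\label{symonds}
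Fix $r$, and consider the finite $2$-groups all of whose subgroups are generated by at most $r$ elements. Their mod $2$ cohomology rings fall into finitely many graded isomorphism classes.
\end{thm}

\begin{proof}[Proof of Theorem \ref{D}]
Each ring in Theorem \ref{symonds} is finitely generated, and so is finite in every degree. An unstable Steenrod algebra action on it is determined by finitely many squares of finitely many generators. So only finitely many unstable algebras occur. By Theorem \ref{hls} there is a number $d_r$ with $d_0(S)\leq d_r$ for all these groups $S$.

Let $\Gamma$ be as in the theorem, with Sylow $2$-subgroup $S$. The map $H_*(S)\to H_*(\Gamma)$ is onto and takes products to products. So Proposition \ref{iterate} holds for $\Gamma$ with $d=d_r$, and hence so does Theorem \ref{room}.

The proofs of Theorems \ref{B} and \ref{C} now apply unchanged. For $n\geq d_r+2$, Theorem \ref{room} shows that $H_n(\Gamma)$ is spanned by products $e_j(g)\cdot z$ with $j\geq2$. This gives the conclusion of Proposition \ref{mod2}, and so that of Theorem \ref{A}. We may therefore take $N_r=d_r+10$.
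\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} C. Allday and V. Puppe, \emph{Cohomological methods in transformation groups}, Cambridge University Press, 1993.

\bibitem{ABP} D. W. Anderson, E. H. Brown and F. P. Peterson, The structure of the Spin cobordism ring, \emph{Ann. of Math.} 86 (1967).

\bibitem{BGR} N. B\'arcenas, L. E. Garc\'ia-Hern\'andez and R. Reinauer, The Gromov-Lawson-Rosenberg conjecture for $\Z/4\times\Z/4$, arXiv:2408.07895.

\bibitem{BKK} M. Bestvina, M. Kapovich and B. Kleiner, Van Kampen's embedding obstruction for discrete groups, \emph{Invent. Math.} 150 (2002).

\bibitem{BGS} B. Botvinnik, P. Gilkey and S. Stolz, The Gromov-Lawson-Rosenberg conjecture for groups with periodic cohomology, \emph{J. Differential Geom.} 46 (1997).

\bibitem{BR} B. Botvinnik and J. Rosenberg, Positive scalar curvature for manifolds with elementary abelian fundamental group, \emph{Proc. Amer. Math. Soc.} 133 (2005).

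\bibitem{BG} R. R. Bruner and J. P. C. Greenlees, \emph{Connective real K-theory of finite groups}, Math. Surveys Monogr. 169, AMS, 2010.

\bibitem{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} 42 (2013).

\bibitem{EF} J. Ebert and G. Frenck, The Gromov-Lawson-Chernysh surgery theorem, \emph{Bol. Soc. Mat. Mex.} 27 (2021).

\bibitem{Fu} S. F\"uhring, A smooth variation of Baas-Sullivan theory and positive scalar curvature, \emph{Math. Z.} 274 (2013).

\bibitem{GL} M. Gromov and H. B. Lawson, The classification of simply connected manifolds of positive scalar curvature, \emph{Ann. of Math.} 111 (1980).

\bibitem{Ha} B. Hanke, Positive scalar curvature on manifolds with odd order abelian fundamental groups, \emph{Geom. Topol.} 25 (2021).

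\bibitem{HLS} H.-W. Henn, J. Lannes and L. Schwartz, Localizations of unstable $A$-modules and equivariant mod $p$ cohomology, \emph{Math. Ann.} 301 (1995).

\bibitem{Jo} M. Joachim, Toral classes and the Gromov-Lawson-Rosenberg conjecture for elementary abelian 2-groups, \emph{Arch. Math.} 83 (2004).

\bibitem{Ku} N. J. Kuhn, Nilpotence in group cohomology, \emph{Proc. Edinb. Math. Soc.} 56 (2013).

\bibitem{Mal} A. Malhotra, \emph{The Gromov-Lawson-Rosenberg conjecture for some finite groups}, PhD thesis, University of Sheffield, 2011, arXiv:1305.0455.

\bibitem{Q} D. Quillen, Elementary proofs of some results of cobordism theory using Steenrod operations, \emph{Adv. Math.} 7 (1971).

\bibitem{RS95} J. Rosenberg and S. Stolz, A ``stable'' version of the Gromov-Lawson conjecture, in \emph{The \v Cech centennial}, Contemp. Math. 181, AMS, 1995.

\bibitem{RS01} J. Rosenberg and S. Stolz, Metrics of positive scalar curvature and connections with surgery, in \emph{Surveys on surgery theory, Vol. 2}, Princeton University Press, 2001.

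\bibitem{Sch} T. Schick, A counterexample to the (unstable) Gromov-Lawson-Rosenberg conjecture, \emph{Topology} 37 (1998).

\bibitem{SY} R. Schoen and S.-T. Yau, On the structure of manifolds with positive scalar curvature, \emph{Manuscripta Math.} 28 (1979).

\bibitem{St92} S. Stolz, Simply connected manifolds of positive scalar curvature, \emph{Ann. of Math.} 136 (1992).

\bibitem{Sy} P. Symonds, Rank, coclass and cohomology, \emph{Int. Math. Res. Not.} (2021).

\bibitem{To} B. Totaro, \emph{Group cohomology and algebraic cycles}, Cambridge University Press, 2014.

\end{thebibliography}
\end{document}
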